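# Arnold diffusion for almost every perturbation and every small ε

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Arnold's diffusion conjecture for convex nearly integrable Hamiltonians $h+\varepsilon P$, in any number $n\ge3$ of degrees of freedom, with no exceptional values of $\varepsilon$. For a typical $P$, in the sense of probability or of Baire category, and for all sufficiently small $\varepsilon$, the action variables can follow any prescribed path on the energy surface to any prescribed accuracy. The main new ingredient is a finiteness theorem for arbitrary Tonelli Hamiltonians: after adding a random potential, the Mañé set of every cohomology class is the closure of boundedly many orbits.

## 1. Results

Let $h\in C^2(\mathbb R^n)$ be superlinear with positive definite Hessian, and let
$$H_\varepsilon(x,p)=h(p)+\varepsilon P(x,p),\qquad (x,p)\in\mathbb T^n\times\mathbb R^n,\quad n\ge 3.$$
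Arnold [A] conjectured that for a general $P$, given neighbourhoods of two tori $\{p=p'\}$ and $\{p=p''\}$ with $h(p')=h(p'')$, some orbit meets both when $\varepsilon$ is sufficiently small.

### Previous results

The known theorems use a weaker notion of genericity, introduced by Mather [M2] and called *cusp-residual*.

- For three, or two and a half, degrees of freedom, the result was announced by Mather [M2] and proved by Cheng [C], Kaloshin–Zhang [KZ] and Marco [Mar].
- In any dimension, Bernard–Kaloshin–Zhang [BKZ] obtained a drift of some positive size depending on $P$.
- The strongest result is due to Cheng–Xue [CX]. In any dimension, in class $C^r$ with $7\le r\le\infty$, they find orbits visiting finitely many prescribed balls, for an open dense set of $P$ and a residual set of $\varepsilon\in(0,\varepsilon_P)$.

These proofs make a further perturbation after $\varepsilon$ has been fixed. They therefore do not give diffusion for all small $\varepsilon$, or for almost all. Even for a drift of some positive size, the statement for all small $\varepsilon$ is Conjecture 1 of Bernard's ICM address [B2].

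The obstacle is that minimizing heteroclinic orbits must be nondegenerate for uncountably many cohomology classes at once. Bernard's forcing theory [B1] assumes that there are finitely many such orbits (his hypothesis (H2)) and leaves the genericity of this assumption open. Bernard–Contreras [BC] proved generic finiteness of the number of static classes. Cheng–Yan [CY] proved generic total disconnectedness of the heteroclinic set along two-dimensional invariant cylinders, using the order structure of twist maps.

### Statements

On a closed connected Riemannian manifold $M$ of dimension $d$, with normalized volume, fix an integer $s>d+2$. The *random potential* is
$$V=\sum_j g_j(1+\mu_j)^{-s/2}e_j ,$$
where $(e_j)$ is an orthonormal basis with $\Delta e_j=\mu_je_j$, $\mu_j\ge0$, and the $g_j$ are independent standard Gaussians. Almost surely $V\in C^r$ for all $r<s-d$. On a flat torus, $V$ is a random Fourier series.

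Let $E>\min h$, let $\psi:[0,1]\to h^{-1}(E)$ be continuous, and let $\delta>0$. A *$(\psi,\delta)$-orbit* is an orbit segment $(x,p):[0,T]\to\mathbb T^n\times \mathbb R^n$ of energy $E$ such that
$$|p(t)-\psi(\vartheta(t))|<\delta\quad\text{for all }t,$$
for some increasing homeomorphism $\vartheta:[0,T]\to[0,1]$. We call $P$ *diffusive at energy $E$* if for every $\psi$ and $\delta$ there is $\varepsilon_0>0$ such that $H_\varepsilon$ has a $(\psi,\delta)$-orbit for **every** $\varepsilon\in(0,\varepsilon_0)$.

**Theorem 1.**

(a) *Let $P\in C^2(\mathbb T^n\times\mathbb R^n)$ be arbitrary. Almost surely, $P+V$ is diffusive at every energy $E>\min h$.*

(b) *Let $E>\min h$ and $2\le r\le\infty$. Let $\mathbb B$ be a closed ball containing $h^{-1}(E)$ in its interior. The perturbations that are diffusive at energy $E$ are residual in $C^r(\mathbb T^n\times\mathbb B)$, and also in $C^r(\mathbb T^n)$.*

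(c) *Both statements hold for time-periodic systems $h(p)+\varepsilon P(t,x,p)$ with $n\ge2$. Here $V=V(t,x)$, there is no energy condition, and $\psi$ is any path in $\mathbb R^n$ in (a), or in the interior of $\mathbb B$ in (b).*

This proves Arnold's conjecture for convex $h$ in the smooth category. Part (c) proves Bernard's conjecture. Choosing $\psi$ to pass through many nonresonant actions gives orbits that become dense in the whole energy surface as $\varepsilon\to0$. We do not treat analytic perturbations, and we give no estimate of the diffusion time.

Call an autonomous Tonelli Hamiltonian on $T^*M$ *tame* if the following hold for all $c\in H^1(M,\mathbb R)$.

- **(T1)** Every compact invariant subset of the Mañé set $\tilde{\mathcal N}(c)$ is the closure of finitely many orbits.
- **(T2)** On every finite regular cover of $M$, the class $c$ has finitely many static classes, and its Mañé set has finitely many orbits outside its Aubry set.
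- **(T3)** On every such cover, the Mañé potential is locally Hölder in $c$, in the uniform norm.

**Theorem 2.** *Let $H_\lambda(x,p)$ be Tonelli Hamiltonians, jointly $C^2$ in $(\lambda,x,p)$, with $\lambda$ in an open subset of $\mathbb R^q$. Let $f(\lambda,w)$ be $C^2$ with $\partial_wf>0$. Almost surely,*
$$H_\lambda(x,p)+f(\lambda,V(x))$$
*is tame for all $\lambda$. The numbers in (T1) and (T2) are bounded in terms of $d$, $s$, $q$, $b_1(M)$ and the degree of the cover.*

So the autonomous form of Bernard's finiteness hypothesis holds almost surely, in every dimension, without any hyperbolicity assumption.

Call a class $c$ *locked* if Mather's function $\alpha$ is constant on a segment $c+[-t,t]k$ with $t>0$ and $0\ne k\in H^1(M,\mathbb Z)$. The next result is non-perturbative.

**Theorem 3.** *Let $H$ be tame, let $E>\min\alpha$, and let $\mathcal C\subset\alpha^{-1}(E)$ be a connected set of locked classes. Given $c_1,\dots,c_l\in\mathcal C$ and neighbourhoods $U_i$ of their Aubry sets, some orbit of energy $E$ visits $U_1,\dots,U_l$ in order.*

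### Method

An isolation argument, in the spirit of [MVV], shows that only boundedly many long almost minimizing curves can be pairwise separated. Erasing loops then shortens any almost minimizing curve to a length polynomial in the inverse accuracy. This makes a union bound over all classes and parameters possible, and proves Theorem 2 (§3). In §4 we adapt Bernard's forcing relation to a fixed energy. In §§5–7 we connect locked classes along simple resonances by a compactness argument. No normal forms or invariant cylinders are used.

## 2. Facts from weak KAM theory

Let $H$ be Tonelli, that is $C^2$ and superlinear with $\partial_p^2H>0$. Let $L$ be its Lagrangian and $\pi:T^*M\to M$ the projection. We identify cohomology classes with harmonic forms, and often identify an orbit with its projection. Put
$$A_c(\gamma)=\int\big(L(\gamma,\dot\gamma)-c(\dot\gamma)+\alpha(c)\big)\,dt .$$
The *Mañé potential* $\phi_c(x,y)$ is the infimum of $A_c$ over curves from $x$ to $y$. The *Peierls barrier* $\phi_c^\infty(x,y)$ is the lower limit, as $T\to\infty$, of the infimum over such curves of duration $T$. The following facts are standard [F, CI, B1].

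**(W1)** The potential $\phi_c$ satisfies the triangle inequality and $|\phi_c(x,y)|\le C\,d(x,y)$. Both $\phi_c$ and $\phi^\infty_c$ are Lipschitz, locally uniformly in $c$. The infimum defining $\phi_c$ may be restricted to curves no faster than the fastest orbit in $\{H\le\alpha(c)+1\}$. A curve of duration $T$ from $x$ to $y$ has action at least $\phi_c^\infty(x,y)-o(1)$, uniformly as $T\to\infty$. Passing to a finite cover does not change $\alpha(c)$.

**(W2)** A *subsolution* is a function with $u(y)-u(x)\le\phi_c(x,y)$. Equivalently, $u$ is Lipschitz and $H(x,c+du)\le\alpha(c)$ almost everywhere; $\alpha(c)$ is the least level at which such a function exists. A curve is *calibrated* by $u$ if, on each subinterval, its action equals the increment of $u$. Calibrated curves are orbits of energy $\alpha(c)$. If $x$ is an interior point of a $u$-calibrated curve, all $u$-calibrated curves starting or ending at $x$ have the same momentum there. The union $Z(u)\subset T^*M$ of the complete calibrated orbits is a compact invariant Lipschitz graph over $\pi Z(u)$.

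**(W3)** The Mañé set $\tilde{\mathcal N}(c)$ is the union of the sets $Z(u)$, and the Aubry set $\tilde{\mathcal A}(c)$ is their intersection. An orbit lies in $\tilde{\mathcal A}(c)$ if and only if $A_c(\gamma|_{[t,t']})=-\phi_c(\gamma(t'),\gamma(t))$ for all $t<t'$. The relation $\phi_c(a,a')+\phi_c(a',a)=0$ splits $\pi\tilde{\mathcal A}(c)$ into compact invariant *static classes*.

The limit set of a calibrated half-orbit lies in $\tilde{\mathcal A}(c)$, over one static class. A calibrated curve with backward limit point $x$ is calibrated by $\phi_c(x,\cdot)$. One with forward limit point $y$ is calibrated by $-\phi_c(\cdot,y)$. The rotation vector of an invariant probability measure on $\tilde{\mathcal A}(c)$ is a subgradient of $\alpha$ at $c$.

**(W4)** A *solution* is a subsolution for which every point is the end of a calibrated backward ray. *Forward solutions* are defined with forward rays. Both notions pass to uniform limits as $c$ varies. A solution $u$ is semiconcave. The union $G(u)\subset T^*M$ of its calibrated backward rays is the closure of the graph of $c+du$.

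The functions $\phi_c^\infty(x,\cdot)$ are solutions, and so are finite-valued infima of solutions. The functions $-\phi_c^\infty(\cdot,y)$ are forward solutions. We have $\phi_c^\infty=\phi_c$ when one argument is in $\pi\tilde{\mathcal A}(c)$. Every solution satisfies
$$u=\min_{a\in\pi\tilde{\mathcal A}(c)}\big(u(a)+\phi_c(a,\cdot)\big).$$
If $\check u$ is a forward solution, each minimum point of $u-\check u$ lies on a complete orbit calibrated by both $u$ and $\check u$.

**(W5)** ([CP, Theorem A]; see also [B1, §4].) If there are finitely many static classes, each is joined to every other by a directed chain of heteroclinic orbits of $\tilde{\mathcal N}(c)$.

## 3. Proof of Theorem 2

Fix a regular cover $N\to M$ of finite degree $D\ge1$, a compact ball of parameters $\lambda$, and $R>0$. We consider only $|c|\le R$ and $\|V\|_\infty\le R$. Countably many such choices suffice. Constants $C$ may depend on them. Curves and Mañé potentials live on $N$, and functions on $M$ are lifted to $N$.

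Choose $C_0\ge1$ bounding $|\alpha(c)|$ and the speeds in (W1). Call a curve *admissible* if its speed is at most $C_0$. For $\theta=(\lambda,c,e)$ with $|e|\le C_0$, put
$$A_\theta(\gamma)=\int\big(L_\lambda(\gamma,\dot\gamma)-f(\lambda,V(\gamma))-c(\dot\gamma)+e\big)\,dt .$$
The parameter $\theta$ has dimension $b=q+b_1(M)+1$. For admissible curves of duration at most $T$, the action $A_\theta$ is $CT$-Lipschitz in $\theta$. Write $\|\chi\|_s^2=\int\chi(1+\Delta)^s\chi$.

**Lemma 3.1 (isolation).** *Let $\chi_1,\dots,\chi_J\ge0$ be smooth functions on $M$ with disjoint supports and $\|\chi_j\|_s\le\beta$. Let $\mathcal F_j$ be fixed nonempty families of admissible curves of bounded duration. Suppose that every $\gamma\in\mathcal F_j$ satisfies*
$$\int\chi_j(\gamma)\,dt\ge\tau>0,\qquad \int\chi_l(\gamma)\,dt=0\quad(l\ne j).\tag{1}$$
*Fix $\theta$ and let $m_j=\inf_{\mathcal F_j}A_\theta$. Then*
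$$\mathbb P\Big(\|V\|_\infty\le R,\ \max_j|m_j-m_1|\le\delta\Big)\le(C\beta\delta/\tau)^{J-1}.$$

*Proof.* Modify $f$ for $|w|>R$ so that $\partial_wf\ge1/C$ everywhere. This does not change the event.

The operator $(1+\Delta)^s$ is local, so the functions $\chi_j/\|\chi_j\|_s$ are orthonormal for the Cameron–Martin norm of $V$. Hence
$$V=V'+\sum_j\xi_j\,\chi_j/\|\chi_j\|_s ,$$
where the $\xi_j$ are independent standard Gaussians, independent of $V'$. Condition on $V'$. By (1), $m_j$ depends only on $\xi_j$, and it decreases in $\xi_j$ at rate at least $\tau/(C\beta)$. So the $m_j$ are conditionally independent, with densities at most $C\beta/\tau$. ∎

We use Turán's theorem in the following form.

**Selection principle.** If each of $2DJ$ indices objects to fewer than $D$ others, then there are $J$ indices none of which objects to another.

From now on, $\rho$ runs through the numbers $2^{-i}$, and
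$$a=s+2d+1,\qquad T=\rho^{-a},\qquad J_1=d+ab+2,\qquad \nu=2DJ_1 .$$
An admissible curve from $x$ to $y$ is *almost minimizing* if $A_c\le\phi_c(x,y)+1$. Its subarcs are then almost minimizing too.

**Lemma 3.2.** *Almost surely, for all small $\rho$ and simultaneously for all $\lambda$ and $c$, there are no $\nu$ almost minimizing curves of duration $T$ whose images are at mutual distance at least $\rho$.*

*Proof.* Cover $M$ by $C\rho^{-d}$ balls $B(z,\rho/20)$. For each, fix a smooth $\chi_z\ge0$ equal to $1$ on the ball and supported in $B(z,\rho/10)$, with $\|\chi_z\|_s\le C\rho^{-s}$.

Suppose that such curves $\gamma_j$ exist. The projection of $\gamma_j$ to $M$ spends time at least $\tau=T\rho^d/C$ in some ball $B(z_j,\rho/20)$. Each of the $D$ lifts of $B(z_j,\rho/4)$ meets at most one of the curves. By the selection principle, we can keep $J_1$ curves so that the projection of $\gamma_l$ avoids $B(z_j,\rho/4)$ for $l\ne j$. The functions $\chi_{z_j}$ then have disjoint supports.

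Let $\mathcal F_j$ be the family of all admissible curves of duration $T$ satisfying (1). It contains $\gamma_j$. At $\theta=(\lambda,c,\alpha(c))$ we have $|m_j|\le C$, by (W1). The same holds at the nearest point of a fixed $T^{-1}$-net of parameters.

Apply Lemma 3.1, and sum over the choices of balls and net point. The probability that such curves exist is at most
$$C\rho^{-dJ_1}\cdot\rho^{-ab}\cdot\rho^{(d+1)(J_1-1)}=C\rho .$$
The Borel–Cantelli lemma concludes the proof. ∎

Distinct minimal invariant sets in $\tilde{\mathcal N}(c)$ lie in the Aubry set, so they have disjoint projections to $N$. By Lemma 3.2 there are fewer than $\nu$ of them. Hence there are fewer than $\nu$ static classes.

**Lemma 3.3 (loop erasure).** *For $\rho$ as in Lemma 3.2, every almost minimizing curve $\gamma$ can be replaced by an admissible curve $\gamma'$ with the same endpoints such that:*

- *$\gamma'$ stays within distance $\rho$ of the image of $\gamma$;*
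- *$\gamma'$ has duration at most $2\nu T$;*
- *$A_c(\gamma')\le A_c(\gamma)+C\rho$.*

*Proof.* Let $t_0$ be the initial time. Suppose that $t_i$ is defined. If less than time $T$ remains, keep the rest of $\gamma$ and stop. Otherwise put $\Gamma_i=\gamma([t_i,t_i+T])$, and let $t_{i+1}\ge t_i+T$ be the last time at which $\gamma$ is within distance $\rho$ of $\Gamma_i$. Choose $t_i'\in[t_i,t_i+T]$ with $d(\gamma(t_i'),\gamma(t_{i+1}))\le\rho$. Replace $\gamma|_{[t_i',t_{i+1}]}$ by a shortest unit-speed geodesic.

The sets $\Gamma_i$ are at mutual distance at least $\rho$, so there are fewer than $\nu$ steps. By (W1), each deleted arc has action at least $-C\rho$. Each inserted arc has action at most $C\rho$. ∎

For fixed $\lambda$, it follows that
$$\|\phi_c-\phi_{c'}\|_\infty\le C\rho+C\rho^{-a}|c-c'|$$
for all small $\rho$. This gives (T3), with exponent $1/(a+1)$.

**Lemma 3.4.** *Let $J_2=b(a+1)+2d+2$. Almost surely, there are no $\lambda$, $c$ and orbits $\gamma_1,\dots,\gamma_{J_2}$ of $\tilde{\mathcal N}(c)$ such that:*

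1. *they have a common backward limit point $x\in N$ and a common forward limit point $y\in N$;*
2. *after projection to $M$, the point $\gamma_j(0)$ is not in the closure of $\gamma_l$ for any $l\ne j$.*

*Proof.* Fix a countable set of smooth nonnegative functions on $M$ such that, for each point and each neighbourhood of it, one of the functions is supported in the neighbourhood and positive at the point. Fix $J_2$ of these functions with disjoint supports, and a rational $\tau>0$.

Let $x',y'$ range over a $\rho$-net of $N$, and $\theta$ over a $(\rho/T)$-net of parameters. Let $\mathcal F_j$ consist of the admissible curves from $x'$ to $y'$ of duration at most $5\nu T$ that satisfy (1). Consider the event that, for some $x',y',\theta$, these families are nonempty and the $m_j$ agree to within $C\rho$. By Lemma 3.1, its probability is
$$O\big(\rho^{-2d}\rho^{-b(a+1)}\rho^{J_2-1}\big)=O(\rho).$$
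Almost surely, for every choice of the functions and of $\tau$, this event occurs for only finitely many $\rho$.

Now suppose that the orbits exist. Choose functions $\chi_j$ with disjoint supports, with $\chi_j(\gamma_j(0))>0$, and with the support of $\chi_j$ at positive distance from the other projected orbits. Choose $\tau\le\min_j\int_0^1\chi_j(\gamma_j)\,dt$.

For small $\rho$, take times $t_-<0$ and $t_+>1$ at which $\gamma_j$ is within $\rho$ of $x$ and of $y$ respectively. Shorten $\gamma_j|_{[t_-,0]}$ and $\gamma_j|_{[1,t_+]}$ by Lemma 3.3. Join the ends by geodesics to net points $x',y'$ nearest to $x,y$. The resulting curve belongs to $\mathcal F_j$ and has action at most $\phi_c(x',y')+C\rho$. Every curve in $\mathcal F_j$ has action at least $\phi_c(x',y')$.

So the $m_j$ agree to within $C\rho$ at $\theta=(\lambda,c,\alpha(c))$, and hence at the nearest net point. The event therefore occurs for every small $\rho$, a contradiction. ∎

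Put $J=2DJ_2\nu^2$, and take any $J$ orbits of $\tilde{\mathcal N}(c)$. Every limit set contains a minimal set. So $2DJ_2$ of these orbits satisfy condition 1 of Lemma 3.4, with common points $x$ and $y$. They all lie in the graph $Z(\phi_c(x,\cdot))$.

*Proof of (T2).* Suppose that the $J$ orbits are distinct and lie outside the Aubry set. The projected Aubry set in $N$ is invariant under deck transformations. It contains the limit points of the orbits, and by the graph property it does not meet the orbits themselves.

So, in $M$, the point $\gamma_j(0)$ can be in the closure of $\gamma_l$ only if $\gamma_l$ passes through one of its $D$ lifts. Each lift lies on at most one orbit of the graph. The selection principle now contradicts Lemma 3.4.

*Proof of (T1).* Take $N=M$. By Lemma 3.4 and the graph property, among any $J$ orbits of $\tilde{\mathcal N}(c)$, one lies in the closure of another.

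Let $Y\subset\tilde{\mathcal N}(c)$ be compact and invariant. The map sending $z\in Y$ to its orbit closure $Y_z$ is lower semicontinuous, so its continuity points are dense. If $z$ is a continuity point and $z\in Y_{z'}$, then $Y_z=Y_{z'}$. Hence the continuity points give fewer than $J$ different sets $Y_z$. Their union is closed and dense in $Y$, so it equals $Y$.

This completes the proof of Theorem 2. ∎

## 4. Forcing on an energy surface

This section adapts the two mechanisms of [B1], which go back to Mather [M1] and Arnold, to a fixed energy $E>\min\alpha$.

Let $\Sigma(c)\subset T^*M$ be the union of the backward rays calibrated by solutions of class $c$ and the forward rays calibrated by forward solutions of class $c$. We include the projections of such rays from the finitely many double covers of $M$. The set $\Sigma(c)$ is compact and depends upper semicontinuously on $c$.

Let $W\subset T^*M$ be open. A closed set $X$ is *$W$-invariant* if it contains every forward orbit segment that starts in $X$ and lies in $W$. We say that $X$ *carries* $c$ if $G(u)\subset X$ for some solution $u$ of class $c$. Write $c\sim_Wc'$ if the same closed $W$-invariant sets carry $c$ and $c'$. This is an equivalence relation.

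The set of classes carried by $X$ is closed. Indeed, let solutions $u_j$ converge to $u$. At a differentiability point of $u$, the $u_j$-calibrated rays converge to the unique $u$-calibrated ray.

Let $\hat M\to M$ be a covering and $u$ a solution. A *window* for $u$ is a compact set $K\subset\hat M$ such that every lift of an orbit of $Z(u)$ that meets $K$ also meets the interior of $K$. A finite union of windows is a window. We lift functions to $\hat M$ without changing notation.

**Lemma 4.1.** *Let $c_j\to c$ in $\alpha^{-1}(E)$. Let $\Sigma(c)\subset W$, and let $X$ be closed and $W$-invariant. Let $u$ be a solution of class $c$ with a nonempty window $K$, and suppose that the part of $G(u)$ over $K$ lies in $X$.*

*Suppose that, for some class $\eta$ with $\alpha(\eta)<E$, the forms $c-\eta$ and $c-c_j$ are exact on $\hat M$. Write $c-c_j=df_j$ with $f_j\to0$ locally uniformly, and define the solutions*
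$$v_j(y)=\min_{x\in K}\big(u(x)+f_j(x)+\phi^\infty_{c_j}(x,y)\big).$$
*Let $y_j$ be differentiability points of $v_j$. Assume that, for every subsequential limit $\check u$ of $\check u_j=-\phi^\infty_{c_j}(\cdot,y_j)$, the function $u-\check u$ attains its global minimum in $K$.*

*Then $z_j=(y_j,c_j+dv_j(y_j))$ belongs to $X$ for large $j$.*

*Proof.* Put $w_j=u+f_j$. On $\hat M$, the increments of $w_j$ are at most $A_{c_j}$, with equality exactly along $u$-calibrated curves. We may assume that $\Sigma(c_j)\subset W$.

*Step 1: long orbits of energy $E$.* Fix $j$. Take curves from a minimizing point $x\in K$ to $y_j$, with durations tending to infinity and actions tending to $\phi_{c_j}^\infty(x,y_j)$. Let $\hat y_i\in\hat M$ be the endpoints of their lifts. For a curve of duration $T$,
$$A_{c_j}(\gamma)=A_\eta(\gamma)+(E-\alpha(\eta))\,T-\int_\gamma(c_j-\eta).\tag{2}$$
Here $A_\eta$ is bounded below, and the last term depends only on the endpoints in $\hat M$. Hence $\hat y_i\to\infty$. Also, curves of bounded action from $K$ to a fixed $\hat y_i$ have bounded duration.

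By Tonelli's theorem, the functional $w_j(\gamma(0))+A_{c_j}(\gamma)$ has a minimizer $\gamma_{j,i}:[0,T_i]\to\hat M$ among curves of any duration from $K$ to $\hat y_i$. This minimizer is an orbit of energy $E$, so $T_i\to\infty$. By (W1), the minimum value tends to $v_j(y_j)$.

Let $t<t'$ be times, possibly depending on $i$. If $T_i-t'\to\infty$, then (W1), applied to the part after $t'$, bounds the minimum value below by
$$(w_j-\check u_j)(\gamma_{j,i}(0))+\Big(A_{c_j}(\gamma_{j,i}|_{[t,t']})-\big[\check u_j\circ\gamma_{j,i}\big]_t^{t'}\Big)-o(1).$$
If $t\to\infty$, then (W1), applied to the part before $t$, bounds it below by
$$v_j(y_j)+\Big(A_{c_j}(\gamma_{j,i}|_{[t,t']})-\big[v_j\circ\gamma_{j,i}\big]_t^{t'}\Big)-o(1).$$
The large parentheses are nonnegative, and $v_j(y_j)=\min_K(w_j-\check u_j)$. So, as $i\to\infty$:

- the starting points accumulate on minimizers of $w_j-\check u_j$ on $K$;
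- limits of pieces far from the end are calibrated by $\check u_j$;
- limits of pieces far from the start are calibrated by $v_j$.

In particular, $\gamma_{j,i}$ lies in $W$ for large $i$, and its terminal point in $T^*M$ tends to $z_j$.

*Step 2: these orbits end in $X$.* Suppose that $z_j\notin X$ along a subsequence, along which $\check u_j\to\check u$. Choose $i=i(j)$ large. Then the terminal point of $\gamma_{j,i}$ is not in $X$. After extraction, $\gamma_{j,i}$ converges to a $\check u$-calibrated ray starting at a minimizer $x$ of $u-\check u$ on $K$. By hypothesis, $x$ is a global minimizer. So $x=\gamma(0)$ for a complete orbit $\gamma$ calibrated by both $u$ and $\check u$.

Extend $\gamma_{j,i}$ to negative times by a $u$-calibrated ray. By (W2), the extended curves converge to $\gamma$. Since $K$ is a window, there is a fixed time $t$ at which they lie in the interior of $K$ for large $j$.

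Starting the curve at time $t$ instead of $0$ does not increase the functional. For $t<0$ this follows from calibration, and for $t>0$ from the subsolution inequality. We thus have a minimizer that starts in the interior of $K$. By the first variation formula and the semiconcavity of $u$, the function $u$ is differentiable at that point and the initial momentum is $c+du$.

This orbit starts in $X$ and lies in $W$. So its terminal point is in $X$, a contradiction. ∎

**Proposition 4.2.** *Let $\mathcal C\subset\alpha^{-1}(E)$ be connected, with $\Sigma(c)\subset W$ for all $c\in\mathcal C$. All classes in $\mathcal C$ are $\sim_W$-equivalent in each of the following cases.*

**(M)** *There are a covering $\hat M$ and a class $\eta$ with $\alpha(\eta)<E$ such that $c-\eta$ is exact on $\hat M$ for all $c\in\mathcal C$. Moreover, for each solution $u$ with class in $\mathcal C$, every orbit of $Z(u)$ has a lift that meets a window.*

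**(A)** *$H$ is tame and every class in $\mathcal C$ is locked.*

*Proof.* Let a closed $W$-invariant set $X$ carry $c\in\mathcal C$, and let $c_j\to c$ in $\mathcal C$. By connectedness, it suffices to show that $X$ carries $c_j$ for large $j$. We may pass to subsequences.

*Case (M).* Let $G(u)\subset X$. By compactness of $Z(u)$, a finite union $K$ of windows meets a lift of every orbit of $Z(u)$. By (W4), every difference $u-\check u$ attains its minimum in $K$. Lemma 4.1 applies to every choice of the $y_j$. Hence $G(v_j)\subset X$ for large $j$.

*Case (A).* Let $\alpha$ be constant on $c+[-t,t]k$, with $k$ primitive. Every loop $\gamma$ then satisfies $A_c(\gamma)\ge t|k(\gamma)|$. On the double cover defined by $k$ modulo $2$, an Aubry point and its deck image therefore lie in different static classes. We work on this cover, following the device of Fathi and of [CP], and lift $X$ and $W$.

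For each static class $S$, choose $a_S\in S$ and put $u_S=\phi_c(a_S,\cdot)$. Say that $S$ is *reached* if $X$ contains the part of $G(u_S)$ over some neighbourhood of $S$. We use the same terminology for the $c_j$, to which the next three claims also apply.

*Claim 1. For a solution $v$ and a static class $S$, there is a static class $S'$ such that $v(a_S)=v(a_{S'})+\phi_c(a_{S'},a_S)$ and $v-u_{S'}$ is constant near $S'$.*

The equality defines a partial order $S'\le S$ on the finite set of static classes. Take $S'$ minimal below $S$. In the formula $v=\min_{S''}(v(a_{S''})+u_{S''})$, only the term $S'$ attains the minimum on $S'$. The same is then true near $S'$.

*Claim 2. If every static class is reached, then $G(v)\subset X$ for every solution $v$.*

A calibrated backward ray is asymptotic to some $S$ and is calibrated by $u_S$. Its remote past lies in $X$, and the whole ray lies in $W$.

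*Claim 3. Let $\gamma\subset\tilde{\mathcal N}(c)$ be heteroclinic from a reached class $S_0$ to a class $S_1\ne S_0$. Suppose that Aubry points $a_j$ of $c_j$ converge to $a\in S_1$. Then, for large $j$, the class $c_j$ has a reached static class $S_j'$, and these static classes accumulate only on $S_1$.*

Put $u=u_{S_0}$, and let $\hat M$ be the universal cover. Choose a point of $\gamma$ in the neighbourhood of $S_0$ over which $G(u)\subset X$. By (T2) and the graph property, $\pi Z(u)$ consists, near this point, of a single arc of $\gamma$. So a small closed ball $K$ around a lift of the point is a window. The function $u+\phi_c(\cdot,a)$ attains its global minimum along $\gamma$.

Define $v_j$ as in Lemma 4.1. Let $S_j'$ be given by Claim 1 for $v_j$ and the static class of $a_j$. Suppose that points $a_j'\in S_j'$ converge to $a'$. By (T3) and (W3), $a'$ is an Aubry point of $c$. Pass to the limit in
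$$v_j(a_j)=v_j(a_j')+\phi_{c_j}(a_j',a_j).$$
We obtain $x\in K$ with
$$\min_K\big(u+\phi_c(\cdot,a)\big)=u(x)+\phi_c(x,a')+\phi_c(a',a).$$
Hence $x$ lies on $\gamma$, and $\phi_c(x,a)=\phi_c(x,a')+\phi_c(a',a)$.

A forward ray from $x$ calibrated by $-\phi_c(\cdot,a')$ is therefore also calibrated by $-\phi_c(\cdot,a)$. So it is $\gamma$. Following it to $S_1$ gives $\phi_c(x,a')=\phi_c(x,a)+\phi_c(a,a')$. Adding the last two equalities shows that $a'\in S_1$.

Consequently, if $y_j$ is within $1/j$ of $S_j'$, then every limit of $\phi_{c_j}^\infty(\cdot,y_j)$ equals $\phi_c(\cdot,a)$ up to a constant. By Lemma 4.1, for large $j$ the set $X$ contains $G(v_j)$ over a neighbourhood of $S_j'$. By Claim 1, $S_j'$ is reached. This proves Claim 3.

Apply Claim 3 to a constant sequence. Together with (W5), it shows that if one static class of a given cohomology class is reached, then all are. Since $X$ carries $c$, Claim 1 gives one reached static class of $c$. So all static classes of $c$ are reached.

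After extraction, Aubry points of $c_j$ converge to a point of some static class $S_1$ of $c$, again by (T3) and (W3). There are at least two static classes, so by (W5) the class $S_1$ has an incoming heteroclinic orbit. By Claim 3, one static class of $c_j$ is reached, and hence all are. By Claim 2, $X$ carries $c_j$. ∎

*Proof of Theorem 3.* Take $W=T^*M$, and assume that the $U_i$ are open. Let $X_i$ be the closure of the set of points of energy $E$ whose past orbit has visited $U_1,\dots,U_i$ in order. Let $X_0=H^{-1}(E)$. These sets are $W$-invariant.

If $X_{i-1}$ carries a class of $\mathcal C$, then by Proposition 4.2 it contains $G(u)$ for a solution $u$ of class $c_i$. Every point of $G(u)$ has a backward iterate in $U_i\cap G(u)$, so $G(u)\subset X_i$. By induction, $X_l$ is nonempty. ∎

## 5. Averaging

In §§5–7 we consider a sequence of Tonelli Hamiltonians
$$H_m=h+\varepsilon_mQ_m,\qquad 0<\varepsilon_m\to0,\qquad\|Q_m-P\|_{C^2}\to0,\qquad \|P\|_{C^2}<\infty .$$
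All statements apply equally to subsequences. Note that $|\alpha_m-h|\le C\varepsilon_m$.

**Lemma 5.1.** *For $c$ in a bounded set, $\Sigma_m(c)\subset\{|p-c|\le C\sqrt{\varepsilon_m}\}$.*

*Proof.* Let $u$ be a solution on $\mathbb T^n$ or on a double cover, and put $\mu=\max_{G(u)}|p-c|$. The oscillation of $u$ is at most $C\mu$. Along a calibrated orbit, strict convexity gives, for some $\kappa>0$,
$$\tfrac{d}{dt}u=(p-c)\cdot\partial_pH_m\ge\kappa|p-c|^2-C\varepsilon_m .$$
Since $|\dot p|\le C\varepsilon_m$, some calibrated segment of duration $\mu/(2C\varepsilon_m)$ satisfies $|p-c|\ge\mu/2$ throughout. Integrating over it gives $\mu^2\le C\varepsilon_m$. Forward solutions are treated in the same way. ∎

Let $\Lambda\subset\mathbb Z^n$ be a primitive lattice with real span $\Pi$. The *slow torus* is $\mathbb T_\Lambda=\mathbb R^n/(\mathbb Z^n+\Pi^\perp)$. Its cotangent fibre and its real cohomology are both $\Pi$.

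For $p_*\in\mathbb R^n$, put $h''=D^2h(p_*)$. Let $U$ be the average of $P(\cdot,p_*)$ along the fibres of $\mathbb T^n\to\mathbb T_\Lambda$. The *slow system* at $p_*$ is
$$\bar H(y,J)=\tfrac12h''(J,J)+U(y),\qquad (y,J)\in\mathbb T_\Lambda\times\Pi .$$
We denote its Lagrangian by $\bar L$ and its Mather function by $\bar\alpha$.

A sequence $c_m\to p_*$ is *adapted to $\Lambda$* if $|k\cdot\nabla h(c_m)|/\sqrt{\varepsilon_m}$ is bounded for each $k\in\Lambda$ and tends to infinity for each $k\in\mathbb Z^n\setminus\Lambda$. Let $q_m$ minimize $h$ on $c_m+\Pi$. Then
$$\xi_m=(c_m-q_m)/\sqrt{\varepsilon_m}\in\Pi$$
is bounded. Its limit $\xi$, when it exists, is the *slow class* of the sequence.

**Lemma 5.2.** *Let $c_m$ be adapted to $\Lambda$, with slow class $\xi$. Then*
$$e_m:=\frac{\alpha_m(c_m)-h(q_m)}{\varepsilon_m}\longrightarrow\bar\alpha(\xi).$$
*Let $u_m$ be solutions of class $c_m$ with $u_m(0)=0$. A subsequence of $u_m/\sqrt{\varepsilon_m}$ converges to a subsolution $v$ of class $\xi$ for the slow system. In the time $\tau=\sqrt{\varepsilon_m}\,t$, the projections to $\mathbb T_\Lambda$ of orbits of $Z(u_m)$ are equi-Lipschitz. Along that subsequence, their limits are orbits of $Z(v)$.*

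*Proof.* The numbers $e_m$ are bounded. By Lemma 5.1, the functions $v_m=u_m/\sqrt{\varepsilon_m}$ are equi-Lipschitz. Extract limits $e$ and $v$.

Put $\Omega_m=\nabla h(q_m)/\sqrt{\varepsilon_m}$. Then $\Omega_m\in\Pi^\perp$, and $|k\cdot\Omega_m|\to\infty$ for $k\notin\Lambda$. Write $p=q_m+\sqrt{\varepsilon_m}\,I$. On $G(u_m)$ the variable $I$ is bounded, and Taylor's formula gives, uniformly,
$$\Omega_m\cdot I+\tfrac12h''(I,I)+P(x,p_*)=e_m+o(1),\qquad x':=\frac{dx}{d\tau}=\Omega_m+h''I+o(1).\tag{3}$$

Take $I=\xi_m+dv_m$. The functions $\Omega_m\cdot dv_m$ are uniformly bounded, so the Fourier coefficients of $v$ vanish outside $\Lambda$. Thus $v$ is a function on $\mathbb T_\Lambda$. Average the first equation of (3) along the fibres, which removes its first term. By convexity, in the limit,
$$\bar H(y,\xi+dv)\le e\quad\text{almost everywhere}.$$

Now consider orbits of $Z(u_m)$. Their projections $y_m$ are equi-Lipschitz by (3). On a bounded interval of $\tau$, calibration and (3) give
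$$\big[v_m\big]=\int(I-\xi_m)\cdot x'\,d\tau=\int\Big(\tfrac12h''(I,I)-P(x,p_*)-\xi_m\cdot y_m'+e_m\Big)d\tau+o(1).$$
The kinetic part of $\bar L(y_m,y_m')$ is
$$\max_{J\in\Pi}\big(h''(J,I)-\tfrac12h''(J,J)\big)+o(1)\le\tfrac12h''(I,I)+o(1).$$
The curves $x(\tau)-\tau\Omega_m$ are equi-Lipschitz, so $\int e^{2\pi ik\cdot x}\,d\tau\to0$ for $k\notin\Lambda$. We may therefore replace $P(x,p_*)$ by $U(y_m)$ in the integral.

By lower semicontinuity of the action, a limit curve $y$ satisfies
$$[v]\ge\int\big(\bar L(y,y')-\xi\cdot y'+e\big)\,d\tau .$$
The reverse inequality holds because $\bar H(y,\xi+dv)\le e$. That bound also gives $e\ge\bar\alpha(\xi)$. Equality on arbitrarily long intervals forces $e=\bar\alpha(\xi)$. ∎

For primitive $k\in\Lambda$, let $\mathcal O_k\subset\Pi$ be the set of $\xi$ such that $\bar\alpha$ is constant on $\xi+[-t,t]k$ for some $t>0$.

**Lemma 5.3 (locking persists).** *Suppose that the slow system satisfies (T1), and let $\xi\in\mathcal O_k$. There is $\kappa>0$ such that, for every adapted sequence $c_m$ with slow class $\xi$, the function $\alpha_m$ is constant on $c_m+[-\kappa,\kappa]\sqrt{\varepsilon_m}\,k$ for large $m$.*

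*Proof.* It suffices to show that, for large $m$, the class $c_m$ minimizes $\alpha_m$ on $c_m+\mathbb Rk$. We then apply this to $c_m\pm\kappa\sqrt{\varepsilon_m}\,k$, with $\kappa$ small, and use convexity.

Take an ergodic measure on the Aubry set of $c_m$. If its rotation vector is orthogonal to $k$, we are done by (W3). Otherwise, along a subsequence and after changing the sign of $k$ if necessary, there are orbits in $Z(u_m)$ along which $k\cdot y_m(\tau)\to\pm\infty$ as $\tau\to\pm\infty$.

Let $v$ be as in Lemma 5.2. Choose $t>0$ with $\bar\alpha(\xi+tk)=\bar\alpha(\xi)$, and a subsolution $v^+$ of class $\xi+tk$. The function
$$F=v^+-v+t\,k\cdot y$$
is defined on the universal cover, and modulo $t$ on $\mathbb T_\Lambda$. It is nonincreasing along $v$-calibrated curves. By (T1), $Z(v)$ contains finitely many minimal sets. Choose $\beta\in\mathbb R$ such that $F$ is not identically $\beta$ modulo $t$ on any of them.

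Shift time so that $0$ is the first time at which $F(y_m)=\beta$. A limit orbit of $Z(v)$ then has $F\le\beta$ for $\tau\le0$, with equality at $0$. By monotonicity, $F\equiv\beta$ on its past. So $F\equiv\beta$ modulo $t$ on a minimal set in its backward limit set, a contradiction. ∎

**Lemma 5.4 (windows persist).** *Let $\Lambda$ have rank two, and let $U$ have finitely many global maximum points. Let $c_m$ be adapted, with slow class $\xi$ satisfying $\bar\alpha(\xi)=\max U$. Assume that:*

- *$\alpha_m(c_m)>\min_{c_m+\Pi}\alpha_m$;*
- *$\pi Z(v)$ is nowhere dense for every slow subsolution $v$ of class $\xi$.*

*Then, for large $m$ and every solution $u$ of class $c_m$, each orbit of $Z(u)$ has a lift that meets a window in $\hat M=\mathbb R^n/(\mathbb Z^n\cap\Pi^\perp)$.*

*Proof.* The classes in $\Pi$ are exact on $\hat M$, and $\hat M$ projects with compact fibres onto the plane $\mathbb R^n/\Pi^\perp$.

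Suppose that the conclusion fails for solutions $u_m$ and orbits $\gamma_m$. Let $v$ be as in Lemma 5.2. Apply (2) with $\eta$ minimizing $\alpha_m$ on $c_m+\Pi$. It shows that the image of $\gamma_m$ in the plane is unbounded. So $\gamma_m$ does not stay over small disjoint discs around the maxima of $U$. After time shifts and extraction, its slow position at time $0$ converges to a point $y_0\in\pi Z(v)$ where the velocity is nonzero.

Take a short segment through $y_0$ transverse to this velocity. Since $\pi Z(v)$ is invariant and nowhere dense, it contains no subsegment. So we can choose the endpoints outside $\pi Z(v)$. Thicken the segment to a thin closed rectangle $K_0$, with $y_0$ in its interior, whose short sides avoid $\pi Z(v)$ and whose long sides are transverse to the orbits of $Z(v)$. Lift it to the plane. Every lifted orbit of $Z(v)$ that meets $K_0$ meets its interior.

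The preimage $K\subset\hat M$ of $K_0$ is a window for $u_m$ when $m$ is large. Otherwise Lemma 5.2 would give a limit orbit meeting $K_0$ but not its interior. A lift of $\gamma_m$ meets $K$, a contradiction. ∎

## 6. The slow systems

For $e\ge0$, put $B_e=\{\bar\alpha\le\max U+e\}\subset\Pi$. For a primitive class $g\in H_1(\mathbb T_\Lambda,\mathbb Z)$, let $F_e(g)$ be the face of $B_e$ on which $\xi\cdot g$ is maximal. Part (ii) below is a form of a theorem of Mather and Bangert [Ba]. Our proof also covers the critical energy.

**Lemma 6.1.** *Suppose that the slow system satisfies (T1).*

(i) *$U$ has finitely many global maximum points, and $0$ is interior to $B_0$.*

*If $\Lambda$ has rank two, then also:*

(ii) *For $e>0$, each face $F_e(g)$ is a nontrivial segment.*

(iii) *Each point of $F_0(g)$ belongs to a nontrivial segment $F_0(g_1)$, for some primitive $g_1$, such that $\pi Z(v)$ is nowhere dense for every subsolution $v$ with class in $F_0(g_1)$.*

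*Proof.* The maxima are equilibria in the Mañé set of class $0$, so there are finitely many. Every class is represented by a closed form that vanishes near the maxima. Small multiples of this form have their graphs in $\{\bar H\le\max U\}$. Since $B_0$ is convex, this proves (i).

*Loops of zero action.* Now let the rank be two. Let $\ell_e$ be the length for the Jacobi metric at energy $\max U+e$. By (i), even $\ell_0$ defines a length metric that induces the usual topology. By Maupertuis' principle,
$$B_e=\{\xi:\ \xi\cdot[\gamma]\le\ell_e(\gamma)\text{ for all loops }\gamma\}.$$
For $\xi\in\partial B_e$, the infimum of the action over the parametrizations of a curve is
$$a(\gamma)=\ell_e(\gamma)-\int_\gamma\xi .$$

Hedlund's lemma [H] says that, on a Riemannian two-torus, the shortest loop in the class $jg$ is $j$ times as long as the shortest loop in the class $g$. So for $e>0$, the maximum of $\xi\cdot g$ on $B_e$ is the length of a shortest loop of class $g$. Letting $e\to0$, the Arzelà–Ascoli theorem gives the same for $e=0$.

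Fix $e\ge0$, a class $\xi\in F_e(g)$, and a subsolution $v$ of class $\xi$. We have just seen that there is a loop of class $g$ with $a=0$.

Let $\mathcal G\subset\pi Z(v)$ be the union of the equilibria, the periodic orbits, and the orbits converging to equilibria at both ends. By (T1), $\mathcal G$ is a finite embedded directed graph. Away from the equilibria, a loop with $a=0$ is a reparametrized $v$-calibrated orbit. Hence the nonconstant loops with $a=0$ are exactly the directed cycles of $\mathcal G$.

The finitely many simple cycles have classes in the open half-plane $\{\xi>0\}$. Choose a simple cycle $\sigma$ whose class $g_1$ is extreme in the angular order. Then $g_1$ is primitive and $\xi\in F_e(g_1)$. There is a primitive $k_1\in\Lambda$ with
$$k_1\cdot g_1=0,\qquad k_1\cdot[\gamma]\ge0\ \text{ for every directed cycle }\gamma.\tag{4}$$
If $e>0$, the simple cycles are disjoint periodic orbits, and so $g_1=g$. For (ii) and the first assertion of (iii), it remains to show that $F_e(g_1)$ is nontrivial.

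*The face is nontrivial.* Pass to the cylinder that covers $\mathbb T_\Lambda$ and has fundamental group $\mathbb Zg_1$. Take a point $o$ on a lift $\hat\sigma$ of $\sigma$. Let $o'$ and $\hat\sigma'$ be their images under the deck transformation that increases $k_1\cdot y$ by $1$. Let $\hat\phi$ be the infimum of $a$ over polygonal paths in the cylinder. We claim that
$$t_+:=\hat\phi(o,o')>t_-:=-\hat\phi(o',o).$$

Otherwise there are closed polygons through $o$ and $o'$ whose actions tend to $0$. Decompose them into simple loops. Each such loop has nonnegative action and class $0$ or $\pm g_1$.

- Loops of class $-g_1$ have action at least $\xi\cdot g_1>0$, so eventually there are none.
- The contractible loops have total length tending to $0$.
- By Arzelà–Ascoli, the loops of class $g_1$ approach the union $\mathcal Y$ of the lifted directed cycles of class $g_1$.

So the polygons lie in arbitrarily small neighbourhoods of $\mathcal Y$. The graph $\mathcal Y$ is periodic and locally finite, so its components are uniformly separated. Hence $o$ and $o'$ lie in the same component. A connected union of directed cycles is strongly connected, so there is a directed path from $o'$ to $o$. Its projection contradicts (4). This proves the claim.

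Let $w$ be $\hat\phi(o,\cdot)$ or $-\hat\phi(\cdot,o)$. Then $\bar H(y,\xi+dw)\le\max U+e$ almost everywhere. Since $a(\sigma)=0$, the function $w-v$ is constant on $\hat\sigma$ and on $\hat\sigma'$. The two constants differ by $t_+$ or $t_-$, respectively.

Restrict $w-t_\pm k_1\cdot y$ to the closed annulus between $\hat\sigma$ and $\hat\sigma'$. It descends to a Lipschitz function on $\mathbb T_\Lambda$, which shows that $\xi+t_\pm k_1\in B_e$. These are two distinct points of $F_e(g_1)$.

*Nowhere density.* Let $e=0$. For every class in $F_0(g_1)$, the loop $\sigma$ has zero action. So for every subsolution $v$ of such a class, $\sigma$ is an invariant subset of $\pi Z(v)$.

Extend the Lipschitz velocity field from $\pi Z(v)$ to the torus. The complement of $\sigma$ is an invariant open annulus. By the Poincaré–Bendixson argument, a limit set meets each transverse segment in this annulus at most once. Hence each orbit closure meets such a segment in a countable set. There are only finitely many equilibria in $\pi Z(v)$, so each orbit closure in $\pi Z(v)$ is nowhere dense. By (T1), $\pi Z(v)$ is a finite union of orbit closures. ∎

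## 7. Moving along resonances

From now on, the $H_m$ are tame and $E>\min h$. Let $[p]_m$ be the radial projection of $p$ onto $\alpha_m^{-1}(E)$, from the minimum point of $h$. Near $h^{-1}(E)$,
$$|[p]_m-p|\le C\big(|h(p)-E|+\varepsilon_m\big).\tag{5}$$

The *rank* of $p\in h^{-1}(E)$ is the rank of the lattice $\mathbb Z^n\cap\nabla h(p)^\perp$. We identify $h^{-1}(E)$ with the unit sphere by the Gauss map, which is a $C^1$ diffeomorphism. A *resonant arc* is an arc of a great circle in some hyperplane $k^\perp$, with $k\in\mathbb Z^n$ primitive, all of whose points have rank at most two and at least one of whose points has rank one.

**Lemma 7.1.** *Any two rank-one points in a small open spherical cap are joined, within the cap, by finitely many resonant arcs.*

*Proof.* First let $\omega,\omega'\in k^\perp$ be points of the cap of rank at most two. The points of $k^\perp$ of rank at least three lie in countably many subspaces $Y$ of codimension two in $k^\perp$. Choose a rank-one point of $k^\perp$ in the cap, outside all the proper subspaces $Y+\mathbb R\omega$ and $Y+\mathbb R\omega'$. The arcs from it to $\omega$ and to $\omega'$ are resonant arcs.

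Now let $\omega\in k^\perp$ and $\omega'\in k'^\perp$ have rank one, with $k'\ne\pm k$. Since $n\ge3$, some hyperplane contains both points. It differs from $k^\perp$ and from $k'^\perp$. A nearby rational hyperplane meets $k^\perp$ and $k'^\perp$ inside the cap. Rank-two points are dense in both intersections. Apply the first case three times. ∎

**Proposition 7.2.** *Let $O\subset\mathbb R^n$ be an open set containing a resonant arc, and put $W=\mathbb T^n\times O$. Suppose that all slow systems of rank one or two at points of the arc satisfy (T1). Then, for any two points $p,p'$ of the arc, $[p]_m\sim_W[p']_m$ for large $m$.*

At a double resonance we combine two known ideas. We move along a level curve of $\bar\alpha$, as in Cheng [C]. We pass through the critical energy along a simple cycle, as in Mather [M2] and Kaloshin–Zhang [KZ].

*Proof.* The conclusion defines an equivalence relation on the arc. So it suffices to prove it for $p'=p_*$ fixed and $p=p(\theta)$ with $\theta>0$ small. Here $p(\cdot)$ is a regular parametrization of the arc starting at $p_*$, in either direction. All classes used below are close to $p_*$, so by Lemma 5.1 their sets $\Sigma_m$ lie in $W$.

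Let $k$ define the arc, and let $\Lambda=\mathbb Z^n\cap\nabla h(p_*)^\perp$.

*Step 1: the simple resonance.* There are $\kappa,\theta_0>0$ and $R\ge0$ such that, for large $m$,
$$\alpha_m\text{ is constant on }[p(\theta)]_m+[-\kappa,\kappa]\sqrt{\varepsilon_m}\,k\quad\text{whenever }R\sqrt{\varepsilon_m}\le\theta\le\theta_0.\tag{6}$$
If $p_*$ has rank one, we can take $R=0$.

To see this, take $\kappa$ from Lemma 5.3 for the lattice $\mathbb Zk$ and the class $0$, which lies in $\mathcal O_k$ by Lemma 6.1(i). If (6) fails, it fails along a sequence $\theta_m\to0$, with $\theta_m/\sqrt{\varepsilon_m}\to\infty$ in the rank-two case.

For $k'\in\Lambda\setminus\mathbb Zk$, the function $k'\cdot\nabla h(p(\theta))$ has a simple zero at $\theta=0$, because the great circle is not contained in $k'^\perp$. By (5), the sequence $[p(\theta_m)]_m$ is therefore adapted to $\mathbb Zk$, with slow class $0$. This contradicts Lemma 5.3.

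By Proposition 4.2(A), all the classes $[p(\theta)]_m$ in (6) are equivalent. This settles the case where $p_*$ has rank one.

*Step 2: rescaling at a double resonance.* Let $\Lambda$ have rank two. From now on we use its slow system. For $\zeta\in T_*=\nabla h(p_*)^\perp$, put
$$c_m(\zeta)=[p_*+\sqrt{\varepsilon_m}\,\zeta]_m=p_*+\sqrt{\varepsilon_m}\,\zeta+O(\varepsilon_m).$$
Any sequence $p_*+\sqrt{\varepsilon_m}(\zeta+o(1))$ is adapted to $\Lambda$. Its slow class is $\operatorname{pr}\zeta$, the $h''$-orthogonal projection of $\zeta$ onto $\Pi\subset T_*$. If the sequence lies in $\alpha_m^{-1}(E)$, then it has the form $c_m(\zeta_m)$ with $\zeta_m\to\zeta$.

Suppose that $\operatorname{pr}\zeta\in\mathcal O_{k'}$ for some primitive $k'\in\Lambda$. Lemma 5.3, applied to sequences $\zeta_m\to\zeta$, gives $\kappa'>0$ and an open ball $\mathcal B(\zeta)\subset T_*$ around $\zeta$ with the following property. For large $m$ and all $\zeta'\in\mathcal B(\zeta)$, the function $\alpha_m$ is constant on $c_m(\zeta')+[-\kappa',\kappa']\sqrt{\varepsilon_m}\,k'$. This has two consequences.

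- By Lemma 5.2, $\operatorname{pr}\mathcal B(\zeta)\subset\mathcal O_{k'}$. So each $\mathcal O_{k'}$ is open.
- By Proposition 4.2(A), all classes in $c_m(\mathcal B(\zeta))$ are equivalent for large $m$.

Let $\mathcal O=\bigcup_{k'}\mathcal O_{k'}$. For points of $\operatorname{pr}^{-1}\mathcal O$, write $\zeta\approx\zeta'$ if $c_m(\zeta)\sim_Wc_m(\zeta')$ for large $m$. The equivalence classes of $\approx$ are open. So each connected subset of $\operatorname{pr}^{-1}\mathcal O$ lies in a single one. In particular, $\zeta\approx\operatorname{pr}\zeta$.

The interior of $B_0$ is a connected subset of $\mathcal O$. It contains $0$ and is dense in $B_0$. Hence
$$\xi\approx0\quad\text{for all }\xi\in\mathcal O\cap B_0.\tag{7}$$

We have $[p(R\sqrt{\varepsilon_m})]_m=c_m(\zeta_m)$ with $\zeta_m\to\zeta_0=R\dot p(0)$. By (6) and Lemma 5.2, $\operatorname{pr}\zeta_0\in\mathcal O_k$. Since $c_m(0)=[p_*]_m$, it remains to prove that every point of $\mathcal O_k\setminus B_0$ is $\approx0$.

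*Step 3: the channels.* Let $\pm g$ be the primitive homology classes annihilated by $k$. The set $\mathcal O_k\setminus B_0$ is the union of the two channels
$$\bigcup_{e>0}\operatorname{relint}F_e(\pm g).$$
They are distinguished by the sign of $\xi\cdot g$, so each is open. On each channel, the function $\bar\alpha-\max U$ is an open map with connected fibres. By Lemma 6.1(ii), it maps onto $(0,\infty)$. So each channel is connected, and it suffices to find one point $\approx0$ in each. We treat the channel of $g$.

*Step 4: from the channel to $B_0$.* Choose $\xi_e\in\operatorname{relint}F_e(g)$. Along a sequence $e\to0$, these points converge to a point of $F_0(g)$. Let $F=F_0(g_1)$ be the segment through this point given by Lemma 6.1(iii), and take $\xi_1\in\operatorname{relint}F$. Then $\xi_1\in\mathcal O\cap B_0$. By (7), all classes in $c_m(\mathcal B(\xi_1))$ are equivalent to $c_m(0)$ for large $m$.

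By Lemma 5.4 and compactness, $F$ has an open neighbourhood $\mathcal U\subset\mathbb R^n$ with the following property. For large $m$, the conclusion of Lemma 5.4 holds at every class $c\in p_*+\sqrt{\varepsilon_m}\,\mathcal U$ that satisfies $\alpha_m(c)=E>\min_{c+\Pi}\alpha_m$.

As $e\to0$, the curve $\partial B_e$ converges to $\partial B_0$, uniformly in polar coordinates about $0$. So we can fix a small $e>0$ for which an arc of $\partial B_e\cap\mathcal U$ joins $\xi_e$ to a point of $\mathcal B(\xi_1)$. Consider the convex functions on $\Pi$ given by
$$\xi\longmapsto\varepsilon_m^{-1}\Big(\alpha_m\big(c_m(\xi_e)+\sqrt{\varepsilon_m}(\xi-\xi_e)\big)-E\Big).$$
They vanish at $\xi_e$, and by Lemma 5.2 they converge to $\bar\alpha-\max U-e$. So they are eventually negative at $0$, and their zero curves converge to $\partial B_e$ in polar coordinates.

For large $m$ we thus obtain an arc in
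$$\alpha_m^{-1}(E)\cap\big(c_m(\xi_e)+\Pi\big)\cap\big(p_*+\sqrt{\varepsilon_m}\,\mathcal U\big)$$
from $c_m(\xi_e)$ to $c_m(\mathcal B(\xi_1))$. Proposition 4.2(M) applies to this arc. Hence $\xi_e\approx0$. ∎

**Proposition 7.3.** *Fix $E$, $\psi$, $\delta$, and $P$ with $\|P\|_{C^2}<\infty$. Suppose that all slow systems of $P$ of rank one or two, at points of $h^{-1}(E)$ within $\delta$ of the path $\psi$, satisfy (T1). Then there are $\varepsilon_0,\rho>0$ such that every tame Tonelli Hamiltonian $h+\varepsilon Q$ with $0<\varepsilon\le\varepsilon_0$ and $\|Q-P\|_{C^2}<\rho$ has a $(\psi,\delta)$-orbit.*

*Proof.* Otherwise there is a sequence $H_m$ as above with no such orbit.

Choose $0=\theta_0<\dots<\theta_l=1$ so that $\psi([\theta_{i-1},\theta_i])$ lies in a small open cap $C_i$, itself contained in an open set $O_i\subset\mathbb R^n$ of diameter less than $\delta$. Choose rank-one points $p_0,\dots,p_l$ with $p_{i-1},p_i\in C_i$. Put $W_i=\mathbb T^n\times O_i$. By Lemma 7.1 and Proposition 7.2, we can fix $m$ such that
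$$[p_{i-1}]_m\sim_{W_i}[p_i]_m\quad\text{and}\quad\Sigma_m([p_{i-1}]_m)\subset W_i\qquad\text{for all }i.$$

Let $Y_0=G(u)$ for a solution $u$ of class $[p_0]_m$. Let $Y_i$ be the set of endpoints of orbit segments of positive duration that start in $Y_{i-1}$ and lie in $W_i$. The closure $\overline{Y_i}$ is $W_i$-invariant and contains $\overline{Y_{i-1}}\cap W_i$. By induction it carries $[p_{i-1}]_m$, and hence $[p_i]_m$.

Thus $Y_l$ is nonempty. There is an orbit of energy $E$, with times $0=t_0<\dots<t_l$, such that $p(t)\in O_i$ on $[t_{i-1},t_i]$. This is a $(\psi,\delta)$-orbit, a contradiction. ∎

## 8. Proof of Theorem 1

**(a)** The fibre average of $V$ is the random potential of the flat torus $\mathbb T_\Lambda$, with the same $s$. Apply Theorem 2 on each of the countably many slow tori of dimension one or two. Take as parameters the point $p_*$ and, independently, the positive definite quadratic form. Almost surely, all these slow systems of $P+V$ satisfy (T1), at every point.

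Let $\chi(p)$ be a compactly supported cutoff equal to $1$ on a large ball. For small $\varepsilon_1$, the Hamiltonians $h+\varepsilon\chi P$ with $0<\varepsilon<\varepsilon_1$ are Tonelli. Apply Theorem 2 with $\lambda=\varepsilon$ and $f=\varepsilon w$. Almost surely, $h+\varepsilon(\chi P+V)$ is tame for all these $\varepsilon$ at once.

Now apply Proposition 7.3, with both $P$ and $Q$ replaced by $\chi P+V$. For every energy whose level set lies inside the ball, and for small $\delta$, the orbits obtained stay where $\chi=1$. A countable exhaustion by balls proves (a).

**(b)** It suffices to treat one pair $(\psi,\delta)$ from a countable family, with the paths dense and $\delta$ small. Having a $(\psi,\delta)$-orbit is an open condition on $(\varepsilon,P)$ in the $C^2$ topology, for small $\varepsilon$. Indeed, the flow depends continuously on the Hamiltonian, and the initial momentum can be adjusted to keep the energy equal to $E$.

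Fix a cutoff $\chi$ supported inside $\mathbb B$ and equal to $1$ near $h^{-1}(E)$. Call $P$ *regular* if its slow systems of rank one and two at points of $h^{-1}(E)$ satisfy (T1). For regular $P$, apply Proposition 7.3 to $\chi P$. We obtain $\varepsilon_0>0$ and a $C^2$-neighbourhood $\mathcal V$ of $P$ with the following property. If $P'\in\mathcal V$, if $V$ is small in $C^2$, and if $0<\varepsilon\le\varepsilon_0$, then $h+\varepsilon(\chi P'+V)$ is Tonelli, and it has a $(\psi,\delta)$-orbit whenever it is tame.

Let $\mathcal V_i$ be the set of $P'\in\mathcal V$ that have a $(\psi,\delta)$-orbit for all $\varepsilon\in[\varepsilon_0/i,\varepsilon_0]$. By compactness of this interval, $\mathcal V_i$ is $C^2$-open.

For finite $r$, choose $s>n+r$. Every $C^r$-ball around $0$ has positive probability. So, by Theorem 2, the set $\mathcal V_i$ is $C^r$-dense in $\mathcal V$. For the same reason, regular perturbations are $C^r$-dense, and hence so is the union of the neighbourhoods $\mathcal V$. The sets $\mathcal V_i$ and this union are $C^2$-open, so smoothing $V$ gives their density for $r=\infty$ as well.

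Thus $\bigcap_i\mathcal V_i$ is residual in $\mathcal V$, and countably many of the sets $\mathcal V$ cover an open dense subset of $C^r$. Only potentials were added, so the argument applies to both spaces in (b).

**(c)** Let $z$ be conjugate to $t$, and lift $\psi$ to the path $(-h(\psi),\psi)$ in $\mathbb R^{1+n}$. The function $e^{z+h(p)}$ has positive definite Hessian. Add to it a smooth convex superlinear function that vanishes on a large ball containing the lifted path in its interior. Call the sum $\tilde h$.

Let $\chi(z,p)$ be a compactly supported cutoff equal to $1$ on that ball, and put
$$\tilde H_\varepsilon=\tilde h+\chi\,e^{z+h}\big(e^{\varepsilon P}-1\big)+1-e^{-\varepsilon V}.$$
This is an autonomous system with $n+1\ge3$ degrees of freedom. Over the ball, its level $\{\tilde H_\varepsilon=1\}$ is
$$\{z+h+\varepsilon(P+V)=0\}.$$
So its orbits there are increasing reparametrizations of orbits of the time-periodic system.

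For small $\varepsilon$, Theorem 2 applies with $f(\varepsilon,w)=1-e^{-\varepsilon w}$. Moreover, $\tilde H_\varepsilon=\tilde h+\varepsilon Q_\varepsilon$, where
$$Q_\varepsilon\longrightarrow\chi\,e^{z+h}P+V\quad\text{in }C^2,$$
uniformly for $P$ and $V$ in $C^2$-bounded sets. On $\tilde h^{-1}(1)$ near the lifted path, this limit equals $P+V$. The arguments for (a) and (b) now apply, using Proposition 7.3 at energy $1$. ∎
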